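# Strongly quasipositive links: Rudolph's braid index question and the transverse sharpness conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every strongly quasipositive link is the closure of a strongly quasipositive braid on the minimal number of strands. This answers a question of Rudolph. We also construct transverse knots for which the Bennequin inequality is sharp but which are not transversely isotopic to any strongly quasipositive braid. So the transverse Bennequin sharpness conjecture is false, although its smooth version was recently proved by Iida and Suzuki.

## 1. Introduction

A braid is *strongly quasipositive* (SQP) if it is a product of the band generators
$$\sigma_{i,j}=(\sigma_{j-1}\cdots\sigma_{i+1})\,\sigma_i\,(\sigma_{j-1}\cdots\sigma_{i+1})^{-1}.$$
A link is SQP if it is the closure of such a braid. The closure of an SQP $n$-braid bounds a *positive braided surface*, made of $n$ discs and one positive band for each generator. A surface isotopic to one of these is *quasipositive*. We write $b(L)$ for the braid index of $L$. Seifert surfaces may be disconnected but have no closed components.

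**Rudolph's question** (see [S1, §1] and [S2, Remark 8.2]). *Is every SQP link $L$ the closure of an SQP braid on $b(L)$ strands?*

The answer was known to be yes when $b(L)\le3$ [S1, IK3], and when $L$ has a minimal braid with fractional Dehn twist coefficient greater than 1 [IK3]. Hayden [H3] proved the analogue for quasipositive braids, but his argument does not preserve strong quasipositivity. The analogue for minimal genus braided surfaces with bands of both signs is false [HS].

**Theorem A.** *Every quasipositive surface $\Sigma\subset S^3$ is isotopic to a positive braided surface with exactly $b(\partial\Sigma)$ discs. In particular, the answer to Rudolph's question is yes.*

A transverse link $T$ in the standard contact sphere $(S^3,\xi)$ satisfies $sl(T)\le-\chi(\Sigma)$ for every Seifert surface $\Sigma$ [Be]. Call $T$ *sharp* if equality holds for some $\Sigma$. Closures of SQP braids are sharp.

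**Transverse sharpness conjecture** ([IK3, Conjecture 2], [H2, Conjecture 4.1]). *Every sharp transverse link is transversely isotopic to the closure of an SQP braid.*

Ito and Kawamuro attribute this problem to Etnyre, Hedden, Rudolph and Van Horn-Morris, among others. It holds for fibered links [He, EV], for closed 3-braids, and for braids with fractional Dehn twist coefficient greater than 1 [IK3]. The strongest general result is due to Iida and Suzuki [IS]: if $sl(T)=-\chi(\Sigma)$, then $\Sigma$ is *smoothly* isotopic to a positive braided surface. Their isotopy is not required to preserve the transverse type. We show that in general it cannot.

**Theorem B.** *There is a transverse knot $T\subset(S^3,\xi)$ of genus $11$ with $sl(T)=21$ that is not transversely isotopic to an SQP braid, in the standard open book or in any other open book supporting $\xi$. It is the closure of a quasipositive braid. Infinitely many knot types contain such a $T$.*

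Theorem B disproves Conjectures 1 and 2 of [IK3] and Conjecture 4.1 of [H2]. On the other hand, Theorem A and [IS] together show that the "stronger form" of [IK3, Conjecture 2] holds for smooth link types.

**Corollary.** *A link type $L$ has a sharp transverse representative if and only if it is the closure of an SQP braid on $b(L)$ strands. In that case every Seifert surface of $L$ of maximal Euler characteristic is isotopic to a positive braided surface with $b(L)$ discs.*

**Method.** We use the key idea of Hayden's paper [H1]. One braids only the part of a surface that carries the positive singularities of its characteristic foliation, keeping other braids fixed. Positive bands then become half-twists in pages, and the remaining annuli are treated separately.

For Theorem A we braid the core of a Legendrian ribbon while its boundary is held fixed as a minimal braid. We then count strands across the remaining annuli, in the spirit of LaFountain and Menasco [LM]. For Theorem B we turn prescribed bands into half-twists, and we detect the result in an irregular branched cover. Neither proof uses [IS].

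## 2. Braiding a ribbon in the complement of a braid

Write points of $S^3$ as $(\sqrt{1-\tau}\,e^{i\varphi},\sqrt\tau\,e^{i\theta})$, and let $\xi=\ker\big((1-\tau)\,d\varphi+\tau\,d\theta\big)$. The braid axis is $O=\{\tau=0\}$, and the pages are the discs $\{\theta=\text{const}\}$. Put $O^*=\{\tau=1\}$. The Reeb field $X=\partial_\theta+\partial_\varphi$ is tangent to $O$ and positively transverse to the pages.

In these terms, a positive braided surface consists of small discs, each meeting $O$ once positively, together with bands. Each band follows an arc in a page and has exactly one tangency with the pages, a positive saddle.

A *Legendrian ribbon* is a thin surface that has a Legendrian graph as a spine and is tangent to $\xi$ along it. Its boundary is a transverse link with $sl=-\chi$. We use the following result of [BI] and [H2, Proposition 3.2].

**(R)** *A positive braided surface, in any open book supporting $\xi$, is isotopic to a Legendrian ribbon by an isotopy that is transverse on the boundary.*

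We need a relative form of the converse.

**Lemma 1.** *Let $K\subset S^3\setminus(O\cup O^*)$ be a possibly empty link along which $d\theta>0$ and $d\varphi>0$. Let $\Lambda$ be a Legendrian graph disjoint from $K$. Then a thin ribbon of $\Lambda$ is isotopic in $S^3\setminus K$ to a positive braided surface.*

*Proof.* We follow the staircase construction of [BI] and [H2, §3.2], and check that it can avoid $K$.

By a Legendrian isotopy in the complement of $K$, put the vertices of $\Lambda$ on $O$. Make the open edges disjoint from $O\cup O^*$, with generic projection to the $(\theta,\varphi)$-torus. This projection is a front of slope $d\varphi/d\theta=-\tau/(1-\tau)<0$.

Deform the front, through $C^0$-close fronts, towards a staircase of horizontal and vertical segments at generic levels. At each self-crossing, turn the steeper strand towards the vertical and the other towards the horizontal.

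The projection of $K$ has positive slope, so it stays transverse to the front and no new crossings with it appear. Keep each existing crossing with $K$ fixed. If $\tau_\Lambda<\tau_K$ there, turn the front monotonically towards the horizontal, which decreases $\tau_\Lambda$. Otherwise turn it towards the vertical, which increases $\tau_\Lambda$. Thus $\Lambda$ never meets $K$.

In the limit, each horizontal segment lifts to a point of $O$. Each vertical segment, together with its two corners, lifts to an arc in a page. So we obtain a graph with vertices on $O$ and edges in distinct pages.

Throughout the deformation the graph lies in a surface transverse to $X$. Near the graph such a surface is unique up to isotopy, and at the start we may take the ribbon. At the end we may take meridian discs of $O$ at the vertices, joined along each edge by a band with one saddle. All signs are positive, because the surface is positively transverse to $X$. ∎

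## 3. Braid foliations

We recall the theory of Bennequin and Birman–Menasco; see [BF, IK1, IK2].

Let $\Sigma$ be a Seifert surface of a closed braid $K$. We call $\Sigma$ *tiled* if it is transverse to $O$, its tangencies with the pages are saddles in distinct pages, and no regular leaf is a circle. The points of $\Sigma\cap O$ are *vertices*. Vertices and saddles have signs.

Every regular leaf joins a positive vertex either to a negative vertex or to $K$. The four separatrices of a saddle end at four distinct points, its *corners*. Two opposite corners are positive vertices. Each of the other two is a negative vertex or a point of $K$.

The *valence* of a vertex is the number of saddles having it as a corner. A vertex is *interior* if no leaf joins it to $K$. Every negative vertex is interior.

Let $v_\pm$ and $s_\pm$ be the numbers of vertices and saddles of each sign. Then $K$ has $v_+-v_-$ strands, and
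$$\chi(\Sigma)=v_++v_--s_+-s_-,\qquad sl(K)=-(v_+-v_-)+(s_+-s_-). \tag{1}$$

Let $G_+$ be the graph on the positive vertices with one edge for each positive saddle, formed by the separatrices to its positive corners. Let $G_-$ be the graph on the negative vertices with one edge for each negative saddle, formed by the separatrices to its two non-positive corners. Edges of $G_-$ may end on $K$. The set
$$U=\Sigma\setminus(K\cup G_-)$$
is an open regular neighbourhood of $G_+$. Hence either graph determines $U$ up to isotopy.

We use two standard moves. Each is realised by an ambient isotopy that ends with a tiled surface.

**(F) Change of foliation** ([BF, Theorem 2.1], [IK2, §3]). *Suppose two saddles of the same sign are consecutive around an interior vertex $v$. Then the hexagon formed by their tiles can be re-tiled along another diagonal, so that only one of the two saddles has $v$ as a corner. All signs and all other tiles are unchanged, and $v$ stays interior.*

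No further hypothesis is needed in $S^3$. Between the two saddles, the leaf at $v$ cuts each page in two. Equality of signs means that the other two corners of the first saddle lie on one side, and those of the second lie on the other side. The two sides can be reparametrised independently in $\theta$, so the saddles can be moved past each other.

This also shows that the leaves at $v$ before the first saddle and after the second have different endpoints. Hence the two saddles at an interior vertex of valence two have opposite signs. An interior vertex cannot have valence one, since a saddle changes the other endpoint of its leaf. It cannot have valence zero, since it would then lie on a sphere.

**(E) Exchange move** ([BF], [IK2, §5]). *Let $v$ be an interior vertex of valence two. Then $v$ and its two tiles can be deleted and its two neighbouring vertices merged into one. The other tiles are unchanged.*

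Both moves preserve $v_+-v_-$ and $v_--s_-$. They also preserve $U$ up to isotopy. Indeed, (F) leaves one of $G_\pm$ unchanged, and (E) changes $G_{\operatorname{sign}(v)}$ only by deleting a vertex of degree one with its edge.

**Lemma 2.** *If an interior vertex $v$ of sign $\varepsilon$ has degree at most one in $G_\varepsilon$, then the number of vertices can be reduced by moves (F) and (E).*

*Proof.* At most one saddle at $v$ has sign $\varepsilon$. While the valence of $v$ is at least three, two consecutive saddles at $v$ have sign $-\varepsilon$, and (F) lowers the valence. When the valence is two, apply (E). ∎

## 4. Proof of Theorem A

Put $L=\partial\Sigma$, $b=b(L)$ and $\chi=\chi(\Sigma)$. By Bennequin's inequality $\Sigma$ has maximal Euler characteristic, so it is incompressible. If $L$ is split, then $\Sigma$ is a split union of quasipositive surfaces, and braid index is additive under split union. The unknot is a trivial case. So we assume that the exterior of $L$ is irreducible and that no component of $\Sigma$ is a disc.

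### Step 1. A ribbon bounded by a minimal braid

By (R), take $\Sigma$ to be a Legendrian ribbon. Its boundary is transversely isotopic to the closure of a braid $\beta_0$ [Be]. Let $\beta_1$ be any $b$-braid representing $L$.

We use the theorem from which Dynnikov and Prasolov [DP] deduce the generalised Jones conjecture: *if $\beta_0$ and $\beta_1$ represent the same oriented link, then some braid $\beta$ is obtained from $\beta_0$ by conjugations and positive (de)stabilisations, and from $\beta_1$ by conjugations and negative (de)stabilisations.*

Write $n$ for the number of strands and $w$ for the exponent sum. Then
$$w(\beta)-n(\beta)=-\chi,\qquad w(\beta)+n(\beta)=w(\beta_1)+b.$$
Bennequin's inequality gives $w(\beta_1)-b\le-\chi$. Hence $n(\beta)\le b$, and so $n(\beta)=b$.

Realise the closure $K$ of $\beta$ so that it is $C^1$-close to the circle $\{\tau=\frac12,\ \varphi=\theta\}$. Then $d\theta>0$ and $d\varphi>0$ along $K$. Since $K$ is transversely isotopic to $\partial\Sigma$, an ambient contact isotopy makes $\Sigma$ a Legendrian ribbon with $\partial\Sigma=K$.

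### Step 2. A tiling whose positive graph contains a spine

Apply Lemma 1 to the core of $\Sigma$. After an isotopy fixing $K$, the surface $\Sigma$ contains a positive braided surface $R$ such that $\Sigma\setminus R$ is a collar of $K$. Perturb $\Sigma$, fixing $R$ and $K$, so that it is transverse to $O$ and $\theta|_\Sigma$ is Morse with distinct critical values.

Choose regular pages separating consecutive critical values. In such a page, every point of $K$ is joined to $O$ by a leaf, for orientation reasons. So each circle leaf bounds a disc in the page that misses $K$ and all arc leaves. Compress $\Sigma$ along all circle leaves in the chosen pages, innermost first, and discard closed components.

Each of these circles misses $R$, because every regular leaf meeting $R$ ends at a vertex. By incompressibility it bounds a disc in $\Sigma$, and this disc lies in the collar. By irreducibility, the new surface is isotopic to $\Sigma$. It still consists of $R$ and a collar.

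Between two consecutive chosen pages, each remaining piece of the surface is one of the following:

- a product family of arcs;
- a saddle between two different arcs;
- a saddle involving one arc and one circle, with the circle capped off.

In the last case the cap cancels the saddle, by an isotopy away from $R$. After these cancellations $\Sigma$ is tiled, and $G_+$ contains a spine of $R$. Using (1) and $sl(K)=-\chi$, we have
$$v_+-v_-=b,\qquad v_-=s_-,\qquad U\text{ contains a spine of }\Sigma. \tag{2}$$

### Step 3. Minimising

Among all tiled surfaces isotopic to $\Sigma$ that satisfy (2), choose one with the fewest vertices. Moves (F) and (E) preserve (2). By Lemma 2, every such minimiser has the following property:

$(*)$ *Every interior vertex of sign $\varepsilon$ has degree at least two in $G_\varepsilon$.*

The degrees of the negative vertices sum to at most $2s_-=2v_-$. So each has degree exactly two, and no edge of $G_-$ ends on $K$. Thus $G_-$ is a union of disjoint circles in the interior of $\Sigma$.

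None of these circles bounds a disc in $\Sigma$. Otherwise, the interior of an innermost such disc would be a component of $U$. The corresponding component of $G_+$ would be a tree with only interior vertices, contradicting $(*)$.

The circles miss a spine, so they lie in a collar of $K$ and are parallel to components of $K$. For each circle $Z\subset G_-$, let $Q_Z$ be the annular component of $U$ adjacent to $Z$ on the side away from the spine. These annuli are distinct. The remaining components of $U$ contain the spine, and their union $U_0$ is $\Sigma$ minus a collar.

### Step 4. Counting

**Claim.** *$Q_Z$ contains at least as many positive vertices as $Z$ contains negative vertices.*

The graph $\Gamma=G_+\cap Q_Z$ is a spine of the annulus $Q_Z$, so it has equally many vertices and edges. It therefore suffices to assign distinct positive saddles in $Q_Z$ to the vertices of $Z$.

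First, each vertex $v\in Z$ is a corner of a positive saddle in $Q_Z$. If it were not, its two negative saddles would be consecutive around it. Move (F) would then produce a minimiser in which $v$ has degree one in $G_-$, contradicting $(*)$.

Second, no positive saddle in $Q_Z$ has two corners on $Z$. If one did, the two separatrices to these corners would cut a disc off $Q_Z$. They cross $\Gamma$ exactly once, at the saddle. The part of $\Gamma$ in the disc would be a nonempty tree, attached to the rest of $\Gamma$ by a single edge. It would contain a vertex of degree one in $G_+$. This vertex would be interior, since the disc is bounded by separatrices and misses $K$. This contradicts $(*)$ and proves the claim.

Summing over $Z$, the annuli $Q_Z$ contain at least $v_-$ positive vertices. So $G_0=G_+\cap U_0$ has at most $v_+-v_-=b$ vertices.

A regular neighbourhood of $G_0$ in $\Sigma$ is a positive braided surface with one disc for each vertex. It is isotopic to $\Sigma$, because $G_0$ is a spine of $U_0$. It cannot have fewer than $b$ discs, by the definition of $b$. This proves Theorem A. ∎

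## 5. Construction of the knot $T$

### 5.1. Branched covers

A *colouring* of a link is a homomorphism $\rho$ from its group to the symmetric group on four letters that sends meridians to transpositions. It defines a four-fold branched cover of $S^3$.

If the link is transverse, the cover carries a contact structure equal to the pullback of $\xi$ outside a thin neighbourhood of the ramification link. If the link is a closed braid, this structure is supported by the lifted open book [Gi, Ca].

An arc with both ends on the link has two *colours*, defined up to simultaneous conjugation. They are the images of the meridians at its ends, connected along the arc. We use three standard facts.

- **(C1)** A positive half-twist along an arc with equal colours lifts to a right-handed Dehn twist. A positive braid stabilisation lifts to a positive stabilisation of the open book.
- **(C2)** If the colours of an arc do not commute, the cube of the half-twist along it preserves the colouring and lifts to the identity mapping class. Indeed, the preimage of a disc neighbourhood of the arc is a pair of discs. This is Montesinos's move.
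- **(C3)** An open book whose monodromy is a product of right-handed Dehn twists supports a fillable, hence tight, contact structure [Gi, LP].

### 5.2. A coloured link

Mark the points $q_k=k$, for $1\le k\le6$, in $S^2=\mathbb C\cup\{\infty\}$. Let $x_k$ be the standard loops around them, based in the lower half-plane. Assign signs and colours as follows.

| | $q_1$ | $q_2$ | $q_3$ | $q_4$ | $q_5$ | $q_6$ |
|---|---|---|---|---|---|---|
| sign | $+$ | $+$ | $-$ | $+$ | $-$ | $-$ |
| $\rho(x_k)$ | $(13)$ | $(13)$ | $(12)$ | $(12)$ | $(24)$ | $(24)$ |

We use two systems of three disjoint arcs. In each system, every arc joins points of opposite signs.

*The arcs $a_i$.* Let $a_1=[q_3,q_4]$. Let $a_2$ and $a_3$ be the upper semicircles joining $q_2$ to $q_5$ and $q_1$ to $q_6$.

*The arcs $d_i$.* Let $h$ be the product of the cubes of the half-twists along $[q_2,q_3]$ and $[q_4,q_5]$. It preserves $\rho$, by (C2). Put $d_i=h([q_{2i-1},q_{2i}])$. These arcs join $q_1$ to $q_3$, $q_2$ to $q_5$, and $q_4$ to $q_6$. Since $\rho$ is trivial on loops missing the segments $[q_{2i-1},q_{2i}]$, it is trivial on loops missing the $d_i$.

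Let $\pi:S^3\to S^2$ be the Hopf fibration whose fibres are the orbits of $\partial_\theta-\partial_\varphi$. Identify its base with our marked sphere so that
$$\pi^{-1}(d_i)=\{\theta+\varphi=\text{const},\ \tfrac14\le\tau\le\tfrac34\},$$
with the positive end at $\tau=\frac34$. The union $F$ of these three annuli is a Legendrian ribbon of three fibres in $\{\tau=\frac12\}$.

Let $L_0=\partial F$. It consists of the fibres over the $q_k$, oriented according to their signs. We colour it by $\rho\circ\pi_*$, again written $\rho$. This colouring is trivial on loops missing $F$.

The annuli $A_i=\pi^{-1}(a_i)$ form a second Seifert surface of $L_0$.

### 5.3. Seven arcs

Call an arc *admissible* if it joins $\partial A_1$ to $\partial A_2\cup\partial A_3$ and its interior misses $A_1\cup A_2\cup A_3$.

*The colours of an admissible arc do not commute.* To see this, note that loops missing $A_1$ map into the group $H=\langle(13),(24)\rangle$. Connect the arc to the base point in the complement of $A_1$. One colour is then $(13)$ or $(24)$. The other is an $H$-conjugate of $(12)$, so it exchanges a letter of $\{1,3\}$ with a letter of $\{2,4\}$.

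Let $\epsilon_1=[q_2,q_3]$. Let $\epsilon_2$ be the arc that starts at $q_2$, runs between $a_1$ and $a_2$, turns around $q_4$, and returns below $a_1$ to end at $q_3$. These two arcs bound a bigon that contains $a_1$ and has $q_4$ as its only interior marked point. Lift them to disjoint admissible arcs $\gamma_1,\gamma_2$.

Oriented band surgery on $L_0$ along $\gamma_1$ and $\gamma_2$ gives a link with six components. As long as the surgered link is disconnected, some point of $\partial A_1$ and some point of $\partial A_2\cup\partial A_3$ lie on different components. So we can choose further disjoint admissible arcs $\gamma_3,\dots,\gamma_7$ such that surgery along all seven gives a knot.

Finally, fix a hyperbolic knot $J$, and tie a small local copy of $J$ in each $\gamma_j$.

### 5.4. Braiding the arcs

By Lemma 1, isotope the whole configuration so that $F$ is a positive braided surface. Then $L_0$ is an SQP closed braid with $sl=-\chi(F)=0$. The loop encircling a band of $F$ misses $F$, so the corresponding half-twist has equal colours. By (C1), the lifted monodromy is a product of right-handed Dehn twists.

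Keeping $L_0$ fixed, isotope each $\gamma_j$ to a chain of arcs that lie in distinct pages and meet at points of $O$. This is the usual construction of an arc presentation. Approximate the projection to the $(\theta,\varphi)$-torus by a staircase which, at each crossing, is vertical if it has the larger $\tau$ and horizontal otherwise. Then push the horizontal segments into $O$.

Suppose a chain has more than one arc. Positively stabilise $L_0$ along its first arc. This pushes a thin finger of $L_0$ along $\gamma_j$, ending in a small loop around $O$ that meets the second arc. The isotopy class of the graph $L_0\cup\bigcup_j\gamma_j$ is unchanged, and the chain is shorter by one.

After finitely many such steps each $\gamma_j$ lies in a page. We still have $sl(L_0)=0$. By (C1), the lifted monodromy is still a product of right-handed Dehn twists.

**Definition.** Let $T$ be the closed braid obtained from $L_0$ by inserting the cube of the positive half-twist along each $\gamma_j$, inside a thin ball neighbourhood $B_j$ of $\gamma_j$.

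Then $T$ has the following properties.

1. It is a knot, because each insertion affects components as a band surgery does. It is the closure of a quasipositive braid, and $sl(T)=21$.
2. It bounds a surface $\Sigma_T$ obtained from $A_1\cup A_2\cup A_3$ by adding three bands in each $B_j$. We have $\chi(\Sigma_T)=-21$. So $T$ is sharp and has genus 11.
3. By (C2), $\rho$ induces a colouring of $T$ with the same lifted monodromy as $L_0$. By (C3), *the branched cover $Y$ of $T$ is tight.*

Let $Y_0$ be the branched cover of $L_0$. The covers $Y$ and $Y_0$ agree outside the preimages of the $B_j$. In both covers these preimages are disjoint unions of balls.

## 6. The Seifert surfaces of $T$

The local knot in $\gamma_j$ gives a copy $E_j$ of the exterior of $J$: take a ball around the local knot and remove $B_j$. It is disjoint from $\Sigma_T$ and meets $\partial B_j$ in an annulus. The core $m_j$ of this annulus is a meridian of $J$.

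The rest of $\partial B_j$ consists of two discs $D_j$ and $D_j'$. Each contains the two endpoints of one strand of $L_0\cap B_j$.

**Lemma 3.** *Let $S$ be a Seifert surface of $T$ with $\chi(S)=-21$. After an isotopy preserving $T$, it meets each $D_j$ and each $D_j'$ in a single arc and misses the rest of $\partial B_j$. The part of $S$ outside the balls, extended by two half-discs in each ball, is then a union of three annuli spanning $L_0$. One of these annuli, $A'$, is carried to $A_1$ by an isotopy of $S^3$ preserving $L_0$.*

*Proof.* Both $S$ and $\Sigma_T$ have minimal genus, so they are incompressible.

*The tori $\partial E_j$ are incompressible in $S^3\setminus T$.* A compressing disc would lie outside $E_j$ and have boundary $m_j$. It could be made disjoint from $\Sigma_T$. Since $T$ is a knot, each of $A_2,A_3$ is joined to $A_1$ by at least two of the arcs. So some closed curve in $\Sigma_T$ passes exactly once through $B_j$. This curve links $m_j$ once, a contradiction.

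*The surface $S$ can be made disjoint from the $E_j$.* Minimise the number of curves in which $S$ meets the tori. All these curves are then essential, both in $S$ and in the tori.

Every loop in $E_j$ has linking number zero with $T$, so $S\cap\partial E_j$ is null-homologous in $\partial E_j$. We may therefore replace $S\cap E_j$ by disjoint annuli, compatibly with orientations, and discard closed components. No discarded component is a sphere, because no piece is a disc. The result is a Seifert surface with Euler characteristic at least $\chi(S)-\chi(S\cap E_j)$.

Since $\chi(S)$ is maximal, $S\cap E_j$ consists of annuli. These are boundary-parallel, because $J$ is hyperbolic. By minimality there are none.

*The surface $S$ meets the discs only in arcs.* Use incompressibility to remove circles of intersection that bound discs in $D_j\setminus T$ or $D'_j\setminus T$. Now $S$ meets each of the fourteen discs in one arc and some circles parallel to $m_j$.

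Cut $S$ along the spheres $\partial B_j$. A piece that misses $T$ is not a disc, since $m_j$ is essential in $S^3\setminus T$. So such a piece has $\chi\le0$.

Consider the pieces that meet $T$, and let $k$ be the total number of intersection circles in their boundaries. Cap off these circles on the other side of the spheres.

- The outer pieces give a Seifert surface of $L_0$. It has no disc component, because any two components of $L_0$ link. So it has $\chi\le0$, with equality only if it consists of annuli.
- The pieces in each $B_j$ give a Seifert surface of a trefoil, which has $\chi\le-1$.

Regluing along the fourteen arcs, we find
$$-21=\chi(S)\le(0-7-k)-14.$$
Hence $k=0$. Since $S$ is connected, there are no circles at all, and the outer part consists of three annuli. We can extend them to $L_0$ by half-discs that miss the interiors of the $\gamma_j$.

*Identification of $A'$.* Let $A'$ be the annulus containing the fibre over $q_4$. It is essential in the exterior of $L_0$, which is a circle bundle over a surface of negative Euler characteristic. So it is isotopic to a vertical annulus $\pi^{-1}(a')$. For orientation reasons, $a'$ joins $q_4$ to a negative marked point.

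Since $A'$ misses the interiors of $\gamma_1$ and $\gamma_2$, each of $\epsilon_1,\epsilon_2$ is properly homotopic off $a'$. Pass to geodesic representatives in a complete finite-area hyperbolic metric on the punctured sphere. Then $a'$ lies in the bigon bounded by $\epsilon_1$ and $\epsilon_2$. The only negative marked point of the bigon is its corner $q_3$, so $a'$ is isotopic to $a_1$. ∎

## 7. Proof of Theorem B

Suppose that $T$ is transversely isotopic to an SQP braid in some open book supporting $\xi$. By (R), $T$ bounds a Legendrian ribbon $S$, and $\chi(S)=-sl(T)=-21$.

Apply the isotopy of Lemma 3 to both $S$ and $\xi$. It preserves $T$ and lifts to $Y$, so the contact structure induced on $Y$ is still tight. We will find two Legendrian unknots in $Y$ that cannot both satisfy the Bennequin–Eliashberg inequality.

### Step 1. Legendrian curves around $A'$

Let $S^+$ be $S$ enlarged by a thin collar. A neighbourhood of the ribbon has contact form $dt+\lambda$, where $\lambda$ is a Liouville form on $S^+$ with outward Liouville field $V$. The contact vector field $t\partial_t+V$ shows that $N=S^+\times[-\delta,\delta]$, with corners rounded, has convex boundary. Its dividing set is $\partial S^+\times\{0\}$. Note that $T$ lies in the interior of $N$.

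Choose a properly embedded arc $\kappa\subset S^+$ that crosses $A'$ from one boundary component to the other and misses the balls $B_j$. Let $\kappa_n$ be its image under $n$ Dehn twists about the core of $A'$. Join $\kappa_n\times\{\delta\}$ to $\kappa\times\{-\delta\}$ along the sides of $N$. This gives a simple closed curve $c_n\subset\partial N$ that misses the balls and crosses the dividing set twice.

By Legendrian realisation [Ho, Theorem 3.7], any one $c_n$ can be made Legendrian by an isotopy in the complement of $T$. Its contact framing is then $-1$ relative to $\partial N$.

Let $D_{\rm in}$ be a disc neighbourhood of $a_1$ in $S^2$, and let $D_{\rm out}$ be the complementary disc. By Lemma 3, $c_n$ is isotopic in $S^3\setminus L_0$ to a section of $\pi$ over $\partial D_{\rm in}$. The isotopy takes the $\partial N$-framing to the framing given by the torus $\pi^{-1}(\partial D_{\rm in})$. As $n$ varies, every isotopy class of section occurs.

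### Step 2. Two discs in the cover

Since $\rho(x_3x_4)=1$, the circle $\partial D_{\rm in}$ has four lifts. So does $c_n$. Place the base point on $\partial D_{\rm in}$ and label the lifts by the sheets $1,\dots,4$.

The manifold $Y_0$ is the pullback of the Hopf bundle to the branched cover of $S^2$ defined by $\rho$. In that cover of $S^2$:

- over $D_{\rm out}$, sheets 1 and 3 form an annulus, ramified over the two *positive* points $q_1,q_2$;
- over $D_{\rm out}$, sheets 2 and 4 form an annulus, ramified over the two *negative* points $q_5,q_6$;
- over $D_{\rm in}$, sheets 3 and 4 are unramified discs.

Cap the two annuli with these two discs. We get discs $\bar\Delta_1$ and $\bar\Delta_2$, bounded by the lifts of $\partial D_{\rm in}$ to sheets 1 and 2.

Let $o_{\rm in}(n)$ and $o_{\rm out}(n)$ be the integer obstructions to extending the section $c_n$ over $D_{\rm in}$ and $D_{\rm out}$. For both $i=1$ and $i=2$, the obstruction to extending its lift over $\bar\Delta_i$ is
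$$2\,o_{\rm out}(n)+o_{\rm in}(n).$$
The sum $o_{\rm out}+o_{\rm in}$ is the Euler number of $\pi$, and $o_{\rm out}(n)$ takes every integer value. So we can fix $n$ for which this obstruction vanishes. Write $c=c_n$, and let $c^1,c^2$ be its lifts to sheets 1 and 2.

The extended sections give embedded discs $\Delta_1,\Delta_2\subset Y_0$ with $\partial\Delta_i=c^i$. Each is a meridian disc of the solid torus over $\bar\Delta_i$, so its framing is the lifted torus framing.

Orient the discs by $S^2$. They then induce the same orientation on $c$. Orient the ramification link $\tilde L_0$ by $L_0$. The list above gives, up to one overall sign,
$$\Delta_1\cdot\tilde L_0=2,\qquad \Delta_2\cdot\tilde L_0=-2.$$

The preimages of the $B_j$ are balls disjoint from $c^1$ and $c^2$. Isotope each disc off these balls, fixing its boundary. This does not change the intersection numbers. Each disc now lies in the common part of $Y_0$ and $Y$. So, for the ramification link $\tilde T\subset Y$,
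$$\big|\Delta_1\cdot\tilde T-\Delta_2\cdot\tilde T\big|=4. \tag{3}$$

### Step 3. The contradiction

Make $c$ Legendrian as in Step 1, carrying the discs along by the lifted isotopy. Then $c^1$ and $c^2$ are Legendrian unknots in $Y$ with $tb=-1$. Since $Y$ is tight, the inequality $tb+|rot|\le-1$ of [El] gives
$$rot(c^1,\Delta_1)=rot(c^2,\Delta_2)=0.$$

Now lift a nowhere-zero section of $\xi$ to the complement of a thin neighbourhood of $\tilde T$. The covering is $z\mapsto z^2$ in the direction normal to $\tilde T$. So the lifted section extends with a zero of index $-1$ on each meridian disc of $\tilde T$. Therefore
$$rot(c^i,\Delta_i)=rot(c)-\Delta_i\cdot\tilde T\qquad(i=1,2).$$
By (3), the two rotation numbers differ by 4. This is a contradiction.

Finally, the exterior of $J$ is a JSJ piece of the exterior of $T$, because $\partial E_j$ is incompressible. A knot exterior has only finitely many JSJ pieces. So varying $J$ gives infinitely many knot types. ∎
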